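# String localization, finite statistics and the Bose–Fermi alternative for particles in quantum spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a translation invariant quantum spin system on $\mathbb Z^d$, $d\ge2$, in an irreducible representation whose energy-momentum spectrum begins with a mass shell of finite multiplicity. We show that this representation determines a gapped ground state, and that outside of any cone it is equivalent to the representation of that state. Thus the superselection criterion, which is a postulate in the operator algebraic theory of anyons, follows from the dynamics. We then define the statistics parameter $\lambda$ of the particle as an exchange amplitude and prove that it cannot vanish. For $d\ge3$ we obtain $\lambda=\pm1/k$ with an integer $k$, so the particle is a para-boson or a para-fermion of finite order. These are lattice counterparts of theorems of Buchholz and Fredenhagen, of Fredenhagen, and of Doplicher, Haag and Roberts. We assume no form of Haag duality and use no perturbation theory.

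## 1 Introduction

The most interesting particles in quantum spin systems cannot be created from the ground state by local operations. Anyons in two dimensions and emergent fermions in three dimensions are of this kind. A single such particle is described by a representation of the observables which is inequivalent to the ground state representation. In exactly solvable models these particles sit at the ends of invisible strings, can be produced in pairs with antiparticles, and obey a definite statistics. One expects all this to follow from the locality of the Hamiltonian alone. In relativistic quantum field theory (QFT) such statements belong to the central structural theorems [BF, DHR, Fr].

Bachmann, Dybalski and Naaijkens [BDN] developed Haag–Ruelle scattering theory for the neutral particles of gapped spin systems, which are bosons. In Section 7.3 of their paper they ask for a model independent theory of charged particles. In this paper we determine the localization and the statistics of such particles.

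Our input is an irreducible, translation covariant representation $\pi$ of the quasilocal algebra $\mathfrak A$. Its energy is bounded below, and the lowest part of its spectrum is a mass shell of finite multiplicity (Definition 2.3). No ground state is given in advance. We prove the following for $d\ge 2$.

1. *Localization* (Theorem 4.1). At infinity all vector states of $\pi$ converge to one pure, translation invariant, gapped ground state. If $\pi_{\rm vac}$ is its representation, then
$$\pi|_{\mathfrak A(\Lambda^c)}\cong\pi_{\rm vac}|_{\mathfrak A(\Lambda^c)}\quad\text{for every cone }\Lambda. \tag{1.1}$$

2. *Finite statistics* (Theorems 5.4 and 5.6). There are contractions $X_{j\to p}$ which create the particle at a point $p$ and leave a remnant at a point $j$. Let $w_p$ be the state of a single particle at $p$. Then the limit of large separations
$$\lambda=\lim\,\langle X_{j\to p}\,w_q,\;X_{j\to q}\,w_p\rangle \tag{1.2}$$
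exists, depends only on $\pi$, and is **different from zero**.

3. *Bose–Fermi alternative* (Theorem 5.7). For $d\ge3$ we have $\lambda=\pm1/k$ with $k\in\mathbb N$. The $n$-particle states carry the para-Bose or para-Fermi representation of the permutation group of order $k$.

The number $\lambda$ is the amplitude for exchanging a given particle with a newly created one, and $1/|\lambda|$ plays the role of the quantum dimension. It is also the amplitude with which the remnant annihilates the *old* particle. In this sense $\lambda\neq0$ says that the remnant is an antiparticle. We show in addition that the pair can be separated arbitrarily far with bounded energy (Proposition 4.2).

The proofs rest on three observations. First, a particle on a mass shell can be bound by a local potential. The trapped particle is a gapped ground state, so the Lieb–Robinson bound gives almost local operators which move it by one site. Their products are string operators, and they yield (1.1). Second, (1.1) provides creation operators which are accurate on the side of the particle. This suffices to study statistics, without any duality assumption. Third, since the spins are finite dimensional, a string operator can be cut into boundedly many products of two commuting halves. Applying the halves in the opposite order creates a pair and then annihilates the original particle, with an amplitude bounded below. If $\lambda$ were zero, the annihilations of many different particles would be mutually orthogonal events, and their probabilities would add up to more than one.

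Let us compare this with earlier work. In QFT, (1.1) is due to Buchholz and Fredenhagen [BF], and the idea of transporting the charge to infinity by almost local operators is theirs. The statistics parameter, and the positivity argument which quantizes it, are due to Doplicher, Haag and Roberts [DHR]. Fredenhagen proved that it is non-zero for massive particles [Fr]. The relativistic theory of statistics assumes Haag duality and uses relativistic spectral properties, neither of which we have at our disposal. According to [BDN], first steps towards a lattice theory were taken in a thesis of Schmitz, which we have not seen.

In the operator algebraic theory of anyons on a lattice [Na, CNN, Og], (1.1) is the definition of a sector, and a form of Haag duality or of asymptotic localization is assumed. Finite quantum dimensions are known in solvable models, and they follow from entropic axioms on the ground state [SKK]. Defining statistics by operators that move particles goes back to Levin and Wen [LW], see also [KL]. The idea that a bond dimension controls the quantum dimension is familiar from tensor networks [Bul], and our use of energy filters follows [HW, BMNS]. To our knowledge, none of the statements 1–3 has been derived before from a spectral assumption on a general spin Hamiltonian.

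Section 2 fixes the framework. In Section 3 we construct traps and string operators. Section 4 treats localization. Section 5, on statistics, is the main part of the paper. Examples are given in Section 6 and open questions in Section 7. One technical step is deferred to the appendix.

## 2 Framework and preliminaries

### 2.1 Quasilocal algebra and dynamics

Let $\Gamma=\mathbb Z^d$, $d\geq2$, with a copy of $M_\ell(\mathbb C)$, $\ell\ge2$, at each site. For $Y\subset\mathbb R^d$ let $\mathfrak A(Y)$ be the $C^*$-algebra generated by the spins in $Y\cap\Gamma$, and let $\mathfrak A=\mathfrak A(\Gamma)$. An observable is *local* if it belongs to $\mathfrak A(Y)$ for a finite $Y$. All representations of $\mathfrak A$ are faithful, and we omit their symbol when an observable acts on a vector.

Let $\mathbb E_Y$ be the trace preserving conditional expectation onto $\mathfrak A(Y)$. It is an average over unitaries localized outside of $Y$, so
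$$\|A-\mathbb E_YA\|\le\sup\{\|[A,B]\|\;:\;B\in\mathfrak A(Y^c),\ \|B\|\le1\}. \tag{2.1}$$

We fix a translation invariant, exponentially decaying interaction from the class considered in [BDN, Section 2.2]. Any translation invariant interaction of finite range is allowed. We write $\tau_x$ for the translations, $\tau_t=e^{t\delta}$ for the dynamics, and $\tau^C_t$ for the dynamics perturbed by a local self-adjoint $C$. We use the Lieb–Robinson bound and the clustering theorem in the following form [NOS, NS, HK].

**Theorem 2.1.** *Let $Y$ be finite, $A\in\mathfrak A(Y)$ and $B\in\mathfrak A(Y')$, with $Y\cap Y'=\emptyset$. There are $c,\mu,v>0$, independent of $A,B,Y,Y'$, such that*
$$\|[\tau^C_t(A),B]\|\le c\,\|A\|\|B\|\,|Y|\,e^{-\mu(\operatorname{dist}(Y,Y')-v|t|)}.$$
*Let $\omega$ be a ground state of $\tau^C$ whose GNS Hamiltonian has zero as a simple isolated eigenvalue. Then, with other constants,*
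$$|\omega(AB)-\omega(A)\omega(B)|\le c\,\|A\|\|B\|\,|Y|\,e^{-\mu\operatorname{dist}(Y,Y')}.$$

### 2.2 Almost local observables

An observable is *almost local* if it can be approximated by observables in balls of radius $r$ with errors $O(r^{-\infty})$. This class is invariant under space-time translations and under smearing with Schwartz functions [BDN, Section 3.3].

Let $\mathcal L$ be the set of almost local observables whose Arveson spectrum (energy-momentum transfer) is a compact subset of $(-\infty,0)\times\mathbb T^d$. It is invariant under $\tau_t$. It contains $\int h(t)\tau_t(A)\,dt$ whenever $A$ is local and $\hat h(E)=\int h(t)e^{iEt}dt$ lies in $C_0^\infty((-\infty,0))$. We need the following bound of Buchholz [Bu], in its lattice form from [BDN, Section 3.3].

**Theorem 2.2.** *Suppose that the space-time translations are unitarily implemented in some representation, with a positive Hamiltonian. Then $\sum_{x}\|\tau_x(B)\psi\|^2<\infty$ for all $B\in\mathcal L$ and all vectors $\psi$ of bounded energy.*

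### 2.3 Particle representations

**Definition 2.3.** An irreducible representation $(\pi,\mathcal H)$ is a *particle representation* if the space-time translations are implemented by a unitary representation $e^{itH}U(x)$ with $\inf\operatorname{Sp}H=0$, and if for some $E_*>0$:

(a) the restriction of $x\mapsto U(x)$ to the range of $P_*=1_{[0,E_*]}(H)$ is contained in a finite multiple of the regular representation of $\Gamma$;

(b) $H$ has spectrum in $(0,E_*)$.

This holds if the bottom of the energy-momentum spectrum consists of finitely many bands, described by wave functions in $L^2$ of the momentum, whose energy is not constant. At higher energies the bands may merge with the continuum.

We will work with a weaker property, which also covers the flat bands of commuting projector models.

**Definition 2.4.** An irreducible representation $(\pi,\mathcal H)$ is *mobile* if:

(a) each $\tau_x$ is implemented by a unitary $U(x)$, and $\tau_t$ is implemented by a group $e^{itH}$;

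(b) there is a local self-adjoint $C$ such that the bottom of the spectrum of $H+C$ is a simple isolated eigenvalue.

We call $C$ a *trap*, and a normalized eigenvector $w$ for this eigenvalue a *trapped state*.

By irreducibility the $U(x)$ form a projective representation, and $U(x)HU(x)^*-H$ is a constant. This constant is zero because $H$ is bounded below. Hence $w_x=U(x)w$ is the trapped state of $\tau_x(C)$. We set $\omega_x=\langle w_x,\cdot\,w_x\rangle$ and $w_0=w$.

## 3 Traps and string operators

### 3.1 Existence of traps

**Proposition 3.1.** *Every particle representation is mobile.*

**Proof.** By Definition 2.3 (a) there are finitely many vectors $\psi_a$ whose translates form a Parseval frame of $P_*\mathcal H$. For $B\in\mathcal L$, Theorem 2.2 gives
$$\|BP_*\|_{\rm HS}^2=\sum_{a,x}\|BU(x)\psi_a\|^2<\infty .$$
Thus $BP_*$ is compact.

Next, we claim that the common kernel of all $B\in\mathcal L$ is contained in $\ker H$. This common kernel is invariant under $e^{itH}$. If the claim fails, it contains a vector $\psi\ne0$ with energy in some interval $[E,E']$, $E>0$. Let $P=1_{[0,E/2]}(H)\neq0$. By irreducibility there is a local $A$ with $PA\psi\ne0$. Choose $\hat h\in C_0^\infty((-\infty,0))$ equal to one on $[-E',-E/2]$, and let $B=\int h(t)\tau_t(A)dt\in\mathcal L$. Then $PB\psi=PA\psi\ne0$, a contradiction.

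By Definition 2.3 (b) there are numbers $E_1<\epsilon<E_*$ and a unit vector $\psi$ with energy in $(0,E_1]$. It is orthogonal to the common kernel. Hence, for a suitable finite family $B_i\in\mathcal L$ and large $n$, the observable
$$K=1-\exp\Big(-n\sum_iB_i^*B_i\Big)$$
satisfies $\langle\psi,K\psi\rangle>E_1/\epsilon$. Moreover $0\le K\le1$, and $KP_*$ is compact.

It follows that $H-\epsilon K$ differs by a compact operator from $H-\epsilon P_*^\perp KP_*^\perp\ge0$, while $\langle\psi,(H-\epsilon K)\psi\rangle<0$. So the bottom of its spectrum is an isolated eigenvalue of finite multiplicity. By Kaplansky's density theorem there is a local self-adjoint $A$ whose compression to this eigenspace has a simple lowest eigenvalue. For small $\eta>0$ the lowest eigenvalue of $H-\epsilon K+\eta A$ is then simple and isolated. This remains true if $K$ is replaced by a sufficiently good local approximation. $\square$

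### 3.2 Transporters

**Lemma 3.2.** *Let $w,w'$ be the trapped states of traps $C,C'$ in a mobile representation. Then there is an almost local contraction $T$ with $Tw=w'$ and $T^*w'=w$.*

**Proof.** Let $H_1$ and $H_2$ be $H+C$ and $H+C'$, shifted so that $H_1w=H_2w'=0$. Choose a local $A$ with $\langle w',Aw\rangle=1$. Choose a Schwartz function $f$ with $\hat f(0)=1$ and with $\hat f$ supported in an interval around zero shorter than both gaps. Put
$$T_0=\int f(t)\,e^{itH_2}Ae^{-itH_1}dt=\int f(t)\,G_t\,\tau^C_t(A)\,dt,\qquad G_t=e^{itH_2}e^{-itH_1}.$$
Then $T_0w=\hat f(H_2)Aw=w'$, and similarly $T_0^*w'=w$.

Up to a phase, $G_t$ solves $\dot G_t=iG_t\tau^C_t(C'-C)$. Hence $G_t\in\mathfrak A$ and
$$\|[G_t,B]\|\le\int_{|u|\le|t|}\|[\tau^C_u(C'-C),B]\|\,du.$$
Let $B$ be localized outside the ball of radius $r$. For $|t|\le r/2v$ we apply Theorem 2.1, and for larger $|t|$ we use the decay of $f$. This gives $\|[T_0,B]\|=O(r^{-\infty})\|B\|$.

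The contraction $T=2T_0(1+T_0^*T_0)^{-1}$ obeys a bound of the same form, so it is almost local by (2.1). Since $T_0^*T_0w=w$, it satisfies $Tw=w'$ and $T^*w'=w$. $\square$

We apply the lemma to $w$ and $w_{e_i}$, $i=1,\dots,d$, translate the results, and adjust phases. For every pair of neighbours $x,x'$ we obtain a contraction $T_{x'x}=T_{xx'}^*$ with $T_{x'x}w_x=w_{x'}$. There is a non-increasing function $\kappa(r)=O(r^{-\infty})$ such that
$$\|T_{x'x}-\mathbb E_{Y^c}T_{x'x}\|\le\kappa(\operatorname{dist}(x,Y))\quad\text{for all }Y. \tag{3.1}$$

For a lattice path $\gamma=(x_0,\dots,x_n)$ we define the *string operator* $V_\gamma=T_{x_nx_{n-1}}\cdots T_{x_1x_0}$. It is a contraction, and
$$V_\gamma w_{x_0}=w_{x_n},\qquad V_\gamma^*w_{x_n}=w_{x_0}. \tag{3.2}$$
Set $\kappa(\gamma,Y)=\sum_i\kappa(\operatorname{dist}(x_i,Y))$. Truncating each factor, we see that
$$V_\gamma\text{ lies within }\kappa(\gamma,Y)\text{ of a contraction in }\mathfrak A(Y^c). \tag{3.3}$$
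By (3.2), $\omega_{x_n}(A)-\omega_{x_0}(A)=\langle w_{x_n},[A,V_\gamma]w_{x_0}\rangle$. Therefore
$$\|(\omega_{x_n}-\omega_{x_0})|_{\mathfrak A(Y)}\|\le2\kappa(\gamma,Y). \tag{3.4}$$

## 4 Localization in cones

Our **standing assumption** from now on is that $\pi$ is a mobile representation. By Proposition 3.1 this includes all particle representations. A *cone* is a circular cone in $\mathbb R^d$ with arbitrary apex and axis, and with opening angle in $(0,\pi)$.

**Theorem 4.1.**

*(a) There is a state $\omega_{\rm vac}$ such that $\pi(\tau_x(A))\to\omega_{\rm vac}(A)1$ weakly as $|x|\to\infty$, for all $A\in\mathfrak A$. It is a pure, translation invariant ground state. In its GNS representation $(\pi_{\rm vac},\mathcal H_{\rm vac},\Omega)$, zero is a simple isolated eigenvalue of the Hamiltonian $H_{\rm vac}$.*

*(b) For every cone $\Lambda$, the restrictions of $\pi$ and $\pi_{\rm vac}$ to $\mathfrak A(\Lambda^c)$ are unitarily equivalent.*

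**Proof.** (a) Let $Y$ be finite and $R\le|x|_\infty\le|x'|_\infty=R'$. Join $x$ to the sphere of radius $R'$ by a path along which $|\cdot|_\infty$ increases at each step. Then continue along this sphere to $x'$ in $O(R')$ steps, which is possible because $d\ge2$. For this path $\kappa(\gamma,Y)=O(R^{-\infty})$. By (3.4) the states $\omega_x$ converge as $|x|\to\infty$.

The limit $\omega_{\rm vac}$ is translation invariant, since $\omega_x=\omega_0\circ\tau_{-x}$. Every weak limit point of $\pi(\tau_x(A))$ commutes with $\pi(\mathfrak A)$. It is therefore a scalar, equal to $\omega_{\rm vac}(A)$.

Let $g>0$ be the gap of $H+C$. For $A\in D(\delta)$ we have
$$\omega_x\big(A^*(-i\delta(A)+[\tau_x(C),A])\big)\ge g\,\big(\omega_x(A^*A)-|\omega_x(A)|^2\big).$$
The commutator vanishes as $|x|\to\infty$. So $\omega_{\rm vac}$ is a ground state and $H_{\rm vac}\ge g(1-|\Omega\rangle\langle\Omega|)$. For a ground state, $e^{itH_{\rm vac}}\in\pi_{\rm vac}(\mathfrak A)''$ [BR, Proposition 5.3.19]. Hence this algebra contains the projection onto the cyclic vector $\Omega$, and $\omega_{\rm vac}$ is pure.

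(b) Letting $x_n\to\infty$ in (3.4), we obtain for every path $\gamma$ from $x$ to infinity
$$\|(\omega_x-\omega_{\rm vac})|_{\mathfrak A(Y)}\|\le2\kappa(\gamma,Y). \tag{4.1}$$
Take $Y=\Lambda^c$, and let $\gamma$ start deep inside $\Lambda$ and follow its axis. Then the right hand side is smaller than $2$, so the two restricted representations are not disjoint. Both are factor representations, because $\pi$ and $\pi_{\rm vac}$ are irreducible. Hence they are quasi-equivalent.

Their commutants are factors which contain $\pi(\mathfrak A(\Lambda))''$ and $\pi_{\rm vac}(\mathfrak A(\Lambda))''$, respectively. Suppose that one of the latter two factors has a normal tracial state. For a local $A$, the translates $\tau_x(A)$ along the axis eventually lie in $\mathfrak A(\Lambda)$. They converge weakly to $\omega_{\rm vac}(A)1$ in either representation, and their trace is constant. So $\omega_{\rm vac}$ would be the trace of $\mathfrak A$, contradicting purity.

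Thus both commutants are infinite. Quasi-equivalent representations on separable spaces with properly infinite commutants are unitarily equivalent [Ta, Section V.3]. $\square$

Let $\Lambda_\pm=\{x:\pm x^1\ge|x^\perp|\}$, where $x=(x^1,x^\perp)$. By (b), the restriction of $\omega_0$ to the complement of $\Lambda_--me_1$ is a vector state of $\pi_{\rm vac}$. By Kadison's transitivity theorem, for all $m$ and $\eta>0$ there is then a *local* unitary $X$ with
$$\big\|\big(\omega_{\rm vac}(X^*\cdot X)-\omega_0\big)|_{\mathfrak A((\Lambda_--me_1)^c)}\big\|\le\eta. \tag{4.2}$$

As a first application we show that the particle can be produced from the ground state with bounded energy.

**Proposition 4.2.** *For every $\epsilon>0$ there are $E,m,m'$ with the following property. For each $y=ne_1$, $n\in\mathbb N$, there is a unit vector in $\mathcal H_{\rm vac}$ of energy at most $E$ whose state is $\epsilon$-close in norm to $\omega_y$ outside of $\Lambda_--me_1$, and to $\omega_{\rm vac}$ outside of $\Lambda_+-m'e_1$.*

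The two cones have a bounded intersection. Apart from the particle at $y$, only this fixed region is excited.

**Proof.** Let $V$ be the string operator along the axis from $0$ to $y$, and let $\eta>0$. By Theorem 2.1, the $\tau_t(T_{x'x})$ with $|t|\le1$ obey (3.1) with another $\kappa$. So for large $m$ all $\tau_t(V)$, $|t|\le 1$, are $\eta$-close to contractions localized outside of $\Lambda_--me_1$, uniformly in $y$.

Choose $X$ as in (4.2) and put $\Psi=VX\Omega$. Outside of this cone the state of $\Psi$ is $O(\eta)$-close to $\omega_y$. In particular $\|\Psi\|^2=1-O(\eta)$. For large $m'$ the operator $VX$ is $\eta$-close to a contraction in $\mathfrak A(\Lambda_+-m'e_1)$. Outside of this second cone the state of $\Psi$ is therefore $O(\sqrt\eta)$-close to $\omega_{\rm vac}$.

Choose $t_0\le1$ such that $\|\tau_t(X)-X\|\le\eta$ and $\|e^{-itH}w-w\|\le\eta$ for $|t|\le t_0$. For these $t$,
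$$\langle\Psi,e^{itH_{\rm vac}}\Psi\rangle=\langle w_y,\tau_t(V)w_0\rangle+O(\eta)=1+O(\eta).$$
Averaging over $|t|\le t_0$ shows that energies above $E=2/t_0$ have probability $O(\eta)$. We remove this component, normalize, and take $\eta$ small. $\square$

## 5 Statistics

### 5.1 The large scale limit

In this section we magnify all distances by a factor $s\to\infty$, which runs through the factorials. Points $p\in\mathbb R^d$ have rational coordinates, so that $sp\in\Gamma$ for large $s$. We abbreviate $w_{sp}$ and $\omega_{sp}$ by $w_p$ and $\omega_p$.

Operators and vectors are bounded sequences indexed by $s$, and $\approx$ means that the difference tends to zero in norm. An operator $A$ is *supported in* a compact set $K$ if, for every neighbourhood $K'$ of $K$, its distance from $\mathfrak A(sK')$ tends to zero. Operators with disjoint supports commute up to $o(1)$.

A *path* is now a polygon. For each segment we fix a lattice path with $O(s)$ steps which stays at bounded distance from the magnified segment, and we make this choice translation covariant. Concatenation defines $V_\gamma$ for polygons. By (3.3) it is supported in $\gamma$. From (4.1) we obtain:

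**Lemma 5.1.** *Let $A$ be supported in $K$, and let $p$ lie in the unbounded component of $\mathbb R^d\setminus K$. Then $\omega_p(A)\approx\omega_{\rm vac}(A)$. In particular, $A\Omega\approx0$ implies $Aw_p\approx0$.*

We say that $\Psi\in\mathcal H_{\rm vac}$ *agrees with $w_p$* on an open set $G$ if $\langle\Psi,A\Psi\rangle\approx\omega_p(A)$ for all $A$ supported in compact subsets of $G$. Since $A$ is an arbitrary bounded sequence, this means norm convergence of the states on $\mathfrak A(sK)$ for every compact $K\subset G$.

**Lemma 5.2.** *Let $\Psi$ and $\Psi'$ agree on $G$ with $w_p$ and $w_q$, respectively. Let $\gamma\subset G$ be a path from $p$ to $q$. Then, for $A$ supported in a compact subset of $G$,*
$$\langle\Psi',A\Psi\rangle\approx\langle w_q,Aw_p\rangle\,\langle\Psi',V_\gamma\Psi\rangle .$$

**Proof.** First let $p=q$ and let $\gamma$ be trivial. Choose a compact neighbourhood $K\subset G$ of the support of $A$. Let $\mathcal H_K$ be the finite dimensional Hilbert space of the spins in $sK$, so that $\mathcal H=\mathcal H_K\otimes\mathcal K$ and $\mathcal H_{\rm vac}=\mathcal H_K\otimes\mathcal K_{\rm vac}$.

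The reduced density matrices of $\Psi$, $\Psi'$ and $w_p$ on $\mathcal H_K$ are asymptotically equal in trace norm. By Uhlmann's theorem [Uh] there are unitaries $u,u':\mathcal K\to\mathcal K_{\rm vac}$ with $\Psi\approx(1\otimes u)w_p$ and $\Psi'\approx(1\otimes u')w_p$.

The unitary $B=1\otimes u'^*u$ lies in $\pi(\mathfrak A((sK)^c))''$. By Kaplansky's theorem, the clustering bound of Theorem 2.1 for $w_p$ extends to such operators. Its constants do not depend on $p$, by covariance. Here $|Y|=O(s^d)$ and the distance is of order $s$, so
$$\langle\Psi',A\Psi\rangle\approx\langle w_p,BAw_p\rangle\approx\omega_p(A)\langle w_p,Bw_p\rangle\approx\omega_p(A)\langle\Psi',\Psi\rangle.$$

In general, (3.2) shows that $V_\gamma V_\gamma^*\Psi'\approx\Psi'$ and that $V_\gamma^*\Psi'$ agrees with $w_p$ on $G$. We apply the first case to the vectors $V_\gamma^*\Psi'$, $\Psi$ and the operator $V_\gamma^*A$. $\square$

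### 5.2 Creation operators

A *source* is a sequence of local unitaries $X_s$, localized in balls of radius $o(s)$, which satisfy (4.2) with $m=m_s\to\infty$ and $\eta=\eta_s\to0$. Sources exist, since $m_s$ and $1/\eta_s$ may grow as slowly as we like.

A path $\gamma$ starting at $j$ is *admissible* if its first segment has a positive $e_1$-component and its other segments are disjoint from $j+\Lambda_-$. For such a path we define the *creation operator*
$$X_\gamma=V_\gamma\,\tau_{sj}(X_s).$$
It is a contraction supported in $\gamma$. If $\gamma\gamma'$ denotes $\gamma$ followed by $\gamma'$, then $X_{\gamma\gamma'}=V_{\gamma'}X_\gamma$.

**Lemma 5.3.** *Let $\gamma,\gamma'$ be admissible paths from $j$ to $p$ and $p'$.*

*(a) If $A$ is supported in a compact set disjoint from $j+\Lambda_-$, then $\langle X_\gamma\Omega,AX_{\gamma'}\Omega\rangle\approx\langle w_p,Aw_{p'}\rangle$.*

*(b) If $p=p'$, then $X_\gamma\Omega\approx X_{\gamma'}\Omega$.*

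*(c) If $B,B'$ are supported in compact sets disjoint from $\gamma$, then $\langle X_\gamma B\Omega,X_\gamma B'\Omega\rangle\approx\langle B\Omega,B'\Omega\rangle$.*

**Proof.** Let $Y=sj-m_se_1+\Lambda_-$. The $i$-th lattice point on the first segment has distance at least $m_s+ci-O(1)$ from $Y$, with $c>0$. The remaining $O(s)$ points have distance of order $s$. Hence $\kappa(\gamma,Y)$ and $\kappa(\gamma',Y)$ tend to zero.

By (3.3), the distance of $V_\gamma^*AV_{\gamma'}$ from $\mathfrak A(Y^c)$ tends to zero. By (4.2), its expectation in $\tau_{sj}(X_s)\Omega$ is asymptotic to $\omega_j(V_\gamma^*AV_{\gamma'})=\langle w_p,Aw_{p'}\rangle$. This proves (a), and the case $A=1$ gives (b).

As $X_\gamma$ is a contraction with $\|X_\gamma\Omega\|\to1$, we have $X_\gamma^*X_\gamma\Omega\approx\Omega$. Commuting $X_\gamma^*X_\gamma$ through $B'$ gives (c). $\square$

We refer to (c) as *dropping a spectator*. Together with (a) it has the following consequence. Consider a product of creation operators with disjoint paths, applied to $\Omega$. Let one of the paths run from $j$ to $p$. Then the vector agrees with $w_p$ on every open set which avoids $j+\Lambda_-$ and the other paths.

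### 5.3 The statistics parameter

A *fork* is a pair $(\alpha,\beta)$ of admissible paths, from a point $j$ to points $p$ and $q$, which meet only in $j$. Its *exchange amplitude* is the scalar product in $\mathcal H$
$$\lambda_s(\alpha,\beta)=\langle X_\alpha w_q,\,X_\beta w_p\rangle. \tag{5.1}$$
Both vectors have particles at $p$ and $q$ and a remnant at $j$. They differ in which particle came from the source. The *standard fork* consists of the segments from $0$ to $e_1+e_2$ and to $e_1-e_2$.

**Theorem 5.4.** *The exchange amplitude of the standard fork converges to a number $\lambda$ which depends only on the equivalence class of $\pi$. The amplitude of every other fork converges to $\lambda$ or to $\bar\lambda$. If $d\ge3$, then $\lambda$ is real.*

**Proof.** *Step 1: shortening an arm.* Let $\alpha=\alpha_0\gamma$, where $\alpha_0$ ends at $p_0$ and $\gamma$ is disjoint from $\beta$. Then $V_\gamma^*$ asymptotically commutes with $X_\beta$, and (3.2) gives
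$$\lambda_s(\alpha,\beta)\approx\langle X_{\alpha_0}w_q,X_\beta V_\gamma^*w_p\rangle=\lambda_s(\alpha_0,\beta).$$
The same applies to the other arm. So every fork can be replaced by its two initial segments.

*Step 2: moving an arm.* Let $\alpha=[j,p]$ and $\beta=[j,q]$. Let $p'$ be so close to $p$ that $[j,p']$ is admissible and the triangle $jpp'$ meets $\beta$ only in $j$. By Step 1 we may extend $\alpha$ by $[p,p']$. By Lemmas 5.3 (b) and 5.1,
$$X_{[j,p][p,p']}\,w_q\approx X_{[j,p']}\,w_q .$$
Thus small changes of $p$, and likewise of $q$, alter the amplitude by $o(1)$. The amplitude is also translation invariant, because the phases from the projective action of $U$ are the same in both vectors in (5.1).

The set of pairs of non-parallel vectors in an open half-space is connected for $d\ge3$. For $d=2$ it has two components, which are exchanged by swapping the vectors. Since $\lambda_s(\beta,\alpha)=\overline{\lambda_s(\alpha,\beta)}$, the last two assertions of the theorem follow once the first is proved.

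*Step 3: independence of the choices.* Take $j=-e_1$, $p=e_2$, $q=-e_2$ and straight paths $\alpha,\beta$. Fix a second trapped state $\tilde w$ with its own transporters. Fix a source for it, defined with the opposite cone $\Lambda_+$, and denote the resulting creation operators by $\tilde X_\gamma$. Let $\alpha',\beta'$ be the segments from $e_1$ to $p$ and $q$.

Lemma 3.2 gives contractions $S_p$, supported in $\{p\}$, with $S_p\tilde w_p=w_p$ and $S_p^*w_p=\tilde w_p$, and likewise $S_q$. The operators $X'_{\alpha'}=S_p\tilde X_{\alpha'}$ and $X'_{\beta'}=S_q\tilde X_{\beta'}$ satisfy Lemma 5.3 (a), with the cone $e_1+\Lambda_+$. Consider
$$\langle X_\alpha X'_{\beta'}\Omega,\;X_\beta X'_{\alpha'}\Omega\rangle.$$
By Lemma 5.3 (a) for $X'$, this is asymptotic to $\lambda_s(\alpha,\beta)$. On the other hand $\alpha\cap\beta'=\beta\cap\alpha'=\emptyset$, so we may reverse both products and apply Lemma 5.3 (a) for $X$. We obtain
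$$\lambda_s(\alpha,\beta)\approx\langle X'_{\beta'}w_p,X'_{\alpha'}w_q\rangle\approx\langle\tilde X_{\beta'}\tilde w_p,\tilde X_{\alpha'}\tilde w_q\rangle .$$
The right hand side involves neither $w$, nor its string operators, nor $X_s$. So a change of any of these alters the amplitude by $o(1)$.

It remains to compare different values of $s$. This is done in Appendix A. $\square$

### 5.4 Finiteness of the statistics

We now use that the spins are finite dimensional. Put $a=-e_1$, $y=e_1$, and let $V=V_{[a,y]}$ be the string operator along the axis.

**Lemma 5.5.** *There are a constant $c>0$ and contractions $L,R$, supported in $[a,0]$ and $[0,y]$, such that $|\langle w_y,LRw_a\rangle|\ge c$ for all large $s$. Moreover $LR=RL$.*

**Proof.** We have $V=T_{s-1}\cdots T_{-s}$, where $T_i$ transports from $ie_1$ to $(i+1)e_1$. Fix $r$ with $\sum_{i\in\mathbb Z}\kappa(r+\sqrt{|i|})\le1/2$. Let $\tilde T_i$ be the conditional expectation of $T_i$ onto the ball of radius $r+\sqrt{|i|}$ around $ie_1$. The product $\tilde V$ of the $\tilde T_i$ satisfies $\|\tilde V-V\|\le1/2$. Hence $|\langle w_y,\tilde Vw_a\rangle|\ge1/2$.

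There is an $i_0$ such that $\tilde T_i$ is localized in $\{x^1\ge0\}$ for $i>i_0$, and in $\{x^1<0\}$ for $i<-i_0$. So $\tilde V=R'ML'$, where $R'$ and $L'$ are localized in these two half-spaces. The middle factor $M$ is a local contraction which does not depend on $s$.

Expanding in matrix units, we write $M=\sum_{m=1}^DM_m^-M_m^+$, with local contractions $M_m^\pm$ in the respective half-spaces. Then
$$\tilde V=\sum_{m=1}^D(M^-_mL')(R'M^+_m).$$
For each $s$, one of these terms has a matrix element of modulus at least $c=1/(2D)$. $\square$

**Theorem 5.6.** *The statistics parameter satisfies $|\lambda|\ge c^2>0$, with $c$ from Lemma 5.5.*

**Proof.** All points below lie in the plane of $e_1$ and $e_2$. Fix $n$. For $k=1,\dots,n$ let $j_k=(-3,k/n)$, and let $x_k$ be the midpoint of $[j_k,a]$. We put
$$X_k=X_{[j_k,x_k]},\qquad t_k=V_{[x_k,a]},\qquad\Psi=X_1\cdots X_n\Omega .$$
The vector $\Psi$ has $n$ particles, at the points $x_k$. Define vectors of norm at most one by
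$$\xi=R\Psi,\qquad\zeta_k=t_k^*L^*Vt_k\Psi .$$

Since $R$ and $t_k$ have disjoint supports, $\langle\zeta_k,\xi\rangle\approx\langle t_k\Psi,V^*LR\,t_k\Psi\rangle$. We drop the spectators $X_m$, $m\ne k$, and apply Lemma 5.3 (a). This gives
$$\langle\zeta_k,\xi\rangle\approx\langle w_y,LRw_a\rangle, \tag{5.2}$$
where the right hand side is the same for all $k$.

Next, let $k>l$. We claim that
$$\limsup_{s\to\infty}|\langle\zeta_k,\zeta_l\rangle|\le|\lambda|. \tag{5.3}$$
The contraction $A=Lt_kt_l^*L^*$ is supported in the tree $K=[x_k,a]\cup[x_l,a]\cup[a,0]$. After dropping the spectators $X_m$, $m\ne k,l$, we have
$$\langle\zeta_k,\zeta_l\rangle\approx\langle X_l\,(Vt_kX_k)\Omega,\;A\,X_k\,(Vt_lX_l)\Omega\rangle .$$
The two brackets are creation operators, for paths from $j_k$ and from $j_l$ to $y$. By Lemma 5.3 (b) we may replace these paths with
$$\alpha:\ j_k\to(-2,2)\to y,\qquad\qquad\alpha':\ j_l\to(-2,-2)\to y .$$
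The path $\alpha$ passes above $K$ and avoids $[j_l,x_l]$. The path $\alpha'$ passes below $K$ and avoids $[j_k,x_k]$. Thus
$$\langle\zeta_k,\zeta_l\rangle\approx\langle X_\alpha X_l\Omega,\;A\,X_{\alpha'}X_k\Omega\rangle.$$

On a small neighbourhood of $K$, the vectors $X_\alpha X_l\Omega$ and $X_{\alpha'}X_k\Omega$ agree with $w_{x_l}$ and $w_{x_k}$. We apply Lemma 5.2 with the path $x_k\to a\to x_l$. Let $\beta$ be the path $j_k\to x_k\to a\to x_l$, which is disjoint from $\alpha'$. We obtain
$$\langle\zeta_k,\zeta_l\rangle\approx\langle w_{x_l},Aw_{x_k}\rangle\,\langle X_\alpha X_l\Omega,\;X_\beta X_{\alpha'}\Omega\rangle .$$
The first factor has modulus at most one. By Lemma 5.3 (a) for the source at $j_l$, the second factor is asymptotic to $\langle X_\alpha w_{x_l},X_\beta w_y\rangle$. This is the exchange amplitude of the fork $(\alpha,\beta)$, so (5.3) follows from Theorem 5.4.

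Combining (5.2), Lemma 5.5 and (5.3), we find
$$n^2c^2\le\limsup_{s\to\infty}\Big|\Big\langle\sum_k\zeta_k,\xi\Big\rangle\Big|^2\le\limsup_{s\to\infty}\Big\|\sum_k\zeta_k\Big\|^2\le n+n(n-1)|\lambda| .$$
Since $c$ does not depend on $n$, we may divide by $n^2$ and let $n\to\infty$. $\square$

### 5.5 The Bose–Fermi alternative

Let $d\ge3$. We place sources at $j_i=ie_2$ and particles at $p_i=e_1+ie_3$, $i=1,\dots,n$. Two distinct segments of the form $[j_i,p_m]$ can meet only in a common endpoint. For a permutation $\sigma\in S_n$ we define the $n$-particle state
$$\Psi_\sigma=X_{[j_1,p_{\sigma(1)}]}\cdots X_{[j_n,p_{\sigma(n)}]}\,\Omega .$$
Let $\operatorname{cyc}(\sigma)$ be the number of cycles of $\sigma$, including fixed points.

**Theorem 5.7.** *Let $d\ge3$. Then $\lambda=\pm1/k$ for some $k\in\mathbb N$, and*
$$\lim_{s\to\infty}\langle\Psi_\sigma,\Psi_{\sigma'}\rangle=\lambda^{\,n-\operatorname{cyc}(\sigma^{-1}\sigma')}. \tag{5.4}$$

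**Proof.** We prove (5.4) by induction on $n$, for arbitrary sets of $n$ sources and $n$ endpoints on the two lines. Put $p=p_{\sigma(1)}$ and $q=p_{\sigma'(1)}$, and write
$$\Psi_\sigma=X_{[j_1,p]}\Phi,\qquad\Psi_{\sigma'}=X_{[j_1,q]}\Phi'.$$
If $p=q$, we drop this spectator. Both $n$ and the number of cycles decrease by one, as required.

If $p\ne q$, then $\Phi'\approx BX_{[j_m,p]}\Omega$ for some $m\ne1$, where $B$ is the product of the remaining creation operators. Their paths avoid $[j_1,p]$, $[j_1,q]$, $[j_m,p]$ and $[j_m,q]$. Hence $\Phi'$ agrees with $w_p$ on a small neighbourhood of the fork $[j_1,p]\cup[j_1,q]$. In the same way $\Phi$ agrees there with $w_q$.

We apply Lemma 5.2 with $A=X_{[j_1,p]}^*X_{[j_1,q]}$ and with the path $\gamma:p\to j_1\to q$. By Theorem 5.4,
$$\langle\Psi_\sigma,\Psi_{\sigma'}\rangle\approx\lambda\,\langle\Phi,V_\gamma\Phi'\rangle.$$
By Lemma 5.3 (b),
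$$V_\gamma\Phi'\approx BV_\gamma X_{[j_m,p]}\Omega\approx BX_{[j_m,q]}\Omega .$$
We are left with a scalar product of the same form, with $n-1$ particles. One cycle has become shorter, and the number of cycles is unchanged. This proves (5.4).

The rest is the positivity argument of [DHR]. We compute the squared norms of $\sum_\sigma\Psi_\sigma$ and $\sum_\sigma\operatorname{sgn}(\sigma)\Psi_\sigma$ from (5.4), and find
$$0\le\sum_{\sigma\in S_n}(\pm\lambda)^{n-\operatorname{cyc}(\sigma)}=\prod_{i=1}^{n-1}(1\pm i\lambda)$$
for both signs and all $n$. By Theorems 5.4 and 5.6, $\lambda$ is real and non-zero. So for one of the signs the factors eventually become negative. The products can stay non-negative only if one factor vanishes, that is, if $1/|\lambda|\in\mathbb N$. $\square$

**Remark 5.8.** For $\lambda=1/k$, the right hand side of (5.4) is the normalized character of $S_n$ acting on $(\mathbb C^k)^{\otimes n}$. For $\lambda=-1/k$ it is this character multiplied by the sign. Thus exactly the Young diagrams with at most $k$ rows, respectively $k$ columns, occur. For $k=1$ the particles are ordinary bosons or fermions.

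## 6 Examples

*Neutral particles.* The representation $\pi_{\rm vac}$ is itself mobile. We may take $w=\Omega$ and let all transporters and sources be the identity. By Theorem 5.4, $\lambda=1$ in this sector, in agreement with the Bose statistics found in [BDN].

*The toric code.* Consider Kitaev's model [Ki], with star operators $A_v$ and plaquette operators $B_f$. Its three charged sectors are translation covariant [Na]. A trap is obtained by reversing the sign of one star term, one plaquette term, or one of each. The amplitude (5.1) reduces to the hopping algebra of [LW], which gives the values $1$, $1$ and $-1$.

*Dispersive anyons.* Models with moving anyons were studied in [BNV]. A simple one is
$$H=\sum_v\tfrac12(1-A_v)+\sum_f\tfrac12(1-B_f)+\epsilon\sum_{\langle uv\rangle}\tfrac12(1-A_uA_v)\,Z_{uv},$$
where $Z_{uv}$ is the Pauli matrix on the edge $uv$ which flips $A_u$ and $A_v$. It conserves the numbers of star and plaquette excitations. In the sector of a single star excitation, the one-particle states form the band $1+2\epsilon(\cos p^1+\cos p^2)$. All other states have energy at least $3-12\epsilon$. For $0<\epsilon<1/8$ this sector is therefore a particle representation, after a shift of the energy.

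In these examples the conclusions can be checked directly. Our theorems apply equally to systems whose ground state is not known explicitly, including any chiral or non-abelian phase with a representation as in Definition 2.3 or 2.4.

## 7 Outlook

### 7.1 Conjugate sectors

We have shown that the remnant of a particle can be produced with bounded energy, and that it annihilates any other particle of the same kind with non-zero amplitude. We have not shown that it generates an irreducible representation, or that this representation contains a mass shell. Under approximate Haag duality, Theorem 4.1 makes $\pi$ an object of Ogata's braided category [Og]. We expect that $\lambda$ is then its categorical statistics parameter, up to the orientation convention, and that Theorem 5.6 yields a dual object. This identification is not proved here.

### 7.2 Restricted mobility

Theorem 4.1 implies that an excitation which cannot be localized in arbitrarily narrow cones does not give rise to a particle representation. This is the expected situation for fractons. Lemma 3.2 still provides string operators along those translations which preserve the sector, so a version of our analysis may apply to excitations confined to planes. It also remains open whether the finite multiplicity in Definition 2.3 is automatic for an isolated, non-constant mass shell.

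## A Convergence of the exchange amplitude

We complete the proof of Theorem 5.4. Let $\lambda(X,s)$ be the amplitude of the standard fork at scale $s$, computed with a local unitary $X$ in place of $X_s$. As lattice paths we take initial pieces of two fixed staircases along the rays through $e_1\pm e_2$. By Step 3 this choice is immaterial.

Let $s\le s'$. Passing from $s$ to $s'$ appends to each arm a piece at distance at least $s$ from the origin. We remove these pieces as in Step 1. The error is bounded by a sum of norms of commutators. Each involves a transporter at a point $x$ of an appended piece, and either $X_s$ or a transporter at a point $x'$ of the other arm.

We have $|x-x'|\ge c(|x|+|x'|)$, and $X_s$ is localized in a ball of radius $o(s)$. By (3.1) the commutators decrease rapidly in $|x|+|x'|$, respectively in $|x|$. Hence
$$\sup_{s'\ge s}|\lambda(X_s,s)-\lambda(X_s,s')|\to0\qquad(s\to\infty).$$

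Now let $s_n\le s_n'$ be any two sequences of factorials tending to infinity. Both $(X_{s_n})$ and $(X_{s'_n})$ are sources for the sequence of scales $s'_n$. Step 3, which holds along any such sequence, gives $\lambda(X_{s_n},s'_n)-\lambda(X_{s'_n},s'_n)\to0$. Therefore $\lambda(X_{s_n},s_n)-\lambda(X_{s_n'},s_n')\to0$, and $\lambda(X_s,s)$ is a Cauchy sequence. $\square$
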